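\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}

\newcommand{\vp}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\mSH}{m\mathrm{SH}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\hh}{\mathsf{h}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Hessian equations and random subvarieties]{Complex Hessian Equations as Limits of Monge-Amp\`ere Equations on Random Subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complex $m$-Hessian equation on a polarized manifold is the almost sure limit of complex Monge-Amp\`ere equations on random $m$-dimensional complete intersections of large degree. Envelopes, energies and equilibrium measures converge as well. It follows that the $m$-subharmonic functions, with arbitrary singularities, are exactly the functions which can be approximated along these subvarieties by logarithms of holomorphic sections. We also prove a sharp slicing inequality for the Hessian energy.
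\end{abstract}

\maketitle


\section{Introduction}


Let $X^n$ be a projective manifold, and let $L$ be a Hermitian line bundle on $X$ whose curvature $\omega$ is a K\"ahler form. Fix $1\leq m<n$, and write $\mSH(X,\omega)$ for the set of $(m,\omega)$-subharmonic functions on $X$. Since the work of B\l ocki \cite{Bl05}, much of the theory of plurisubharmonic (psh) functions and the Monge-Amp\`ere operator has been rebuilt for these functions and the Hessian operator $(\omega+dd^c\vp)^m\wedge\omega^{n-m}$. See \cite{HMW10, DK17, LN15}, and more recently \cite{KLL26, PSWZ26}.

The part of pluripotential theory which involves holomorphic sections has resisted this treatment. Chu and McCleerey \cite{CM22}, in their study of the singularities of $m$-sh functions along submanifolds, single out two obstacles. An $m$-sh function is not an admissible weight for the $\overline\partial$-equation, so Demailly approximation \cite{Dem92} is unavailable. Its restriction to a submanifold is not $m$-sh, so slicing arguments are unavailable as well. Bergman kernels have since been applied to Hessian type equations by Fu-Li-Zhang-Zhang \cite{FLZZ26}, for potentials which are also quasi-psh.

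In this paper we show that the $m$-subharmonic potential theory of $X$ is the limit of the ordinary pluripotential theory of its typical $m$-dimensional subvarieties. This gives a way around both obstacles. Let $s_1,\ldots,s_{n-m}$ be independent standard Gaussian sections of $L^k$, and set:
\[
Y_k:=\{s_1=\dots=s_{n-m}=0\}.
\]
For large $k$, this is almost surely a connected submanifold of dimension $m$. Nothing is assumed about the joint law of the $Y_k$ for different $k$. We write $\nu_Z$ for the normalized volume measure of $\omega$ on a submanifold $Z$.

\begin{theorem}\label{equation_intro}
Almost surely, the following holds for all $f\in C^\infty(X)$ and $T>0$. Let $\vp_k$ be the $\omega$-psh solution of the Monge-Amp\`ere equation:
\[
(\omega+dd^c\vp_k)^m=e^{(\vp_k-f)/T}\,\omega^m\quad\text{ on }Y_k,
\]
and let $\vp$ be the $(m,\omega)$-sh solution of the Hessian equation:
\[
(\omega+dd^c\vp)^m\wedge\omega^{n-m}=e^{(\vp-f)/T}\,\omega^n\quad\text{ on }X.
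\]
Then $\int_{Y_k}|\vp_k-\vp|^q\,d\nu_{Y_k}\rightarrow0$ as $k\to\infty$, for every $1\leq q<\infty$.
\end{theorem}

By Shiffman-Zelditch \cite{SZ99, SZ08}, the currents $k^{m-n}[Y_k]$ converge to $\omega^{n-m}$, and Theorem \ref{equation_intro} is a fully nonlinear counterpart of this fact. Equidistribution alone does not imply it. In a product of elliptic curves, unions of translates of the coordinate subtori can also equidistribute, but the equation then decouples over the components. Note also that $\omega+dd^c\vp$ generally has negative eigenvalues, so $\vp$ itself need not be $\omega$-psh on $Y_k$.

There is a companion statement for envelopes. For a submanifold $Z$ of dimension at least $m$, let $P_Zf$ be the largest $(m,\omega)$-sh function on $Z$ lying below $f$. Let $H_m$ be the normalized Hessian operator of $Z$, and $E_m$ its energy functional (see Section \ref{section_background}). On $Y_k$, these are the psh envelope, the Monge-Amp\`ere operator and the Monge-Amp\`ere energy.

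\begin{theorem}\label{envelope_intro}
Almost surely, for every $f\in C^0(X)$ we have:
\[
\int_{Y_k}|P_{Y_k}f-P_Xf|\,d\nu_{Y_k}\rightarrow0,\qquad E_m(P_{Y_k}f)\rightarrow E_m(P_Xf),
\]
and $H_m(P_{Y_k}f)\rightarrow H_m(P_Xf)$ weakly as measures on $X$.
\end{theorem}

Since $L^2$ methods apply on $Y_k$, we obtain a description of all $m$-sh functions, however singular, which makes no reference to the eigenvalues of the complex Hessian.

\begin{corollary}\label{sections_intro}
A function $\vp\in L^1(X)$ agrees almost everywhere with an element of $\mSH(X,\omega)$ if and only if:
\[
\inf_{N\geq1,\ S\in H^0(X,L^N)}\ \int_{Y_k}\Big|\frac1N\log|S|-\vp\Big|\,d\nu_{Y_k}\longrightarrow0\quad\text{ in probability.}
\]
\end{corollary}

The theorems of Berman \cite{Ber09} and Berman-Boucksom-Witt Nystr\"om \cite{BBW11} also acquire Hessian versions. Given $f\in C^0(X)$, let $S_1,\ldots,S_d$ be a basis of $H^0(Y_k,L^N)$ which is orthonormal in $L^2(e^{-2Nf}\nu_{Y_k})$. Let $\mu_{k,N}$ be the uniform probability measure on a Fekete configuration, that is, on points $x_1,\ldots,x_d\in Y_k$ maximizing $|\det S_i(x_j)|\,e^{-N\sum f(x_j)}$.

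\begin{corollary}\label{Fekete_intro}
Almost surely, for every $f\in C^0(X)$:
\[
\lim_{k\to\infty}\lim_{N\to\infty}\int_{Y_k}\Big|\frac1{2N}\log\sum_i|S_i|^2-P_Xf\Big|\,d\nu_{Y_k}=0,
\]
and $\lim_{k}\lim_{N}\mu_{k,N}=H_m(P_Xf)$ weakly.
\end{corollary}

One half of the proof is an exact slicing inequality, which holds in every degree.

\begin{theorem}\label{slicing_intro}
Suppose that $X\subset\CP^N$ and that $\omega$ is the restriction of the Fubini-Study form. Let $m\leq p<n$, and let $Y$ be the intersection of $X$ with a uniformly distributed linear subspace of codimension $n-p$. Then for every bounded upper semicontinuous function $f$:
\[
\EE\big[E_m(P_Yf)\big]\geq E_m(P_Xf).
\]
Moreover, if $\vp\in\mSH(X,\omega)$, then $\{\vp=-\infty\}\cap Y$ is almost surely an $m$-polar subset of $Y$. In particular, it is pluripolar in $Y$ when $p=m$.
\end{theorem}

Thus the positivity which is lost on restriction can be restored by taking an envelope, at no average cost in energy. Equality holds when $f$ is $\omega$-psh. For estimates on the energy and capacity of slices in the psh case, see \cite{ACKPZ09}.

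\medskip

We prove Theorems \ref{equation_intro} and \ref{envelope_intro} by showing that $E_m(\vp_k)\to E_m(\vp)$ and then differentiating in the data, as in Berman-Boucksom \cite{BB10}. Theorem \ref{slicing_intro} bounds the expectation of $E_m(\vp_k)$ from below. For the upper bound, we show that $-E_m(\vp_k)$ becomes a psh function of $(s_1,\ldots,s_{n-m})$ after adding a term which is typically of size $\log k/k$. It therefore concentrates near its maximum, and it suffices to exhibit \emph{one} subvariety with the right energy. We build this subvariety from copies of a complete intersection $W$ in a very general abelian variety. The G\aa rding cone enters at this point: by theorems of Mattuck \cite{Mat58} and Demailly-P\u aun \cite{DP04}, every constant, strictly $m$-positive form restricts to a K\"ahler class on $W$.

The argument does not give a rate of convergence, and it does not cover the equation without the factor $e^{\vp/T}$.

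The paper is organized as follows. Section \ref{section_background} collects the known results which we use, together with some elementary estimates. Theorem \ref{slicing_intro} is proved in Section \ref{section_slicing}, and the concentration estimate (Proposition \ref{concentration}) in Section \ref{section_concentration}. The special subvariety is constructed in Section \ref{section_construction} (Proposition \ref{special}). Section \ref{section_convergence} contains the proofs of Theorems \ref{equation_intro} and \ref{envelope_intro} and of their corollaries.


\section{Background and Notation}\label{section_background}


We set $r:=n-m$, $dd^c:=\frac{\sqrt{-1}}{\pi}\partial\overline\partial$ and $\theta_u:=\theta+dd^cu$. The Poincar\'e-Lelong formula for a section $s$ of $L^k$ reads $dd^c\log|s|=[s=0]-k\omega$. Throughout, $(Z,\omega)$ denotes a connected compact K\"ahler manifold of dimension $p\geq m$.

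\begin{definition}
A real $(1,1)$-form $\alpha$ on $Z$ is {\bf $m$-positive} if $\alpha^j\wedge\omega^{p-j}\geq0$ for $1\leq j\leq m$, and {\bf strictly $m$-positive} if these inequalities are strict. Given a closed form $\theta$, a smooth function $u$ is (strictly) {\bf $(m,\theta)$-sh} if $\theta_u$ is (strictly) $m$-positive. For non-smooth functions, we use the usual weak definition \cite{Bl05, LN15}. When $m=0$ there is no condition.
\end{definition}

At each point, the strictly $m$-positive forms make up an open convex cone. The restriction of a (strictly) $m$-positive form to a complex hyperplane is (strictly) $(m-1)$-positive.


\subsection{The Hessian Operator and its Energy}


For $0\leq j\leq m$, define:
\[
H_j(u):=\frac{\omega_u^j\wedge\omega^{p-j}}{\int_Z\omega^p},\qquad E_j(u):=\frac1{j+1}\sum_{i=0}^j\int_Zu\,H_i(u).
\]
These make sense when $u$ is $C^{1,1}$, or bounded and $(j,\omega)$-sh. The measure $H_j(u)$ has total mass $1$, and it is the derivative of $E_j$ at $u$. For bounded $(j,\omega)$-sh functions $v,w$, integration by parts gives:
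\begin{gather}
E_j(w)\leq E_j(v)+\int_Z(w-v)\,H_j(v),\label{concave}\\
0\leq\int_Z(w-v)\,H_j(v)\leq(j+1)\big(E_j(w)-E_j(v)\big)\quad\text{ if }v\leq w.\label{monotone}
\end{gather}
The same holds when the background form in $\omega_u$ is replaced by a closed, strictly $j$-positive form $\theta$. We also use the comparison principle $\int_{\{v<w\}}H_m(w)\leq\int_{\{v<w\}}H_m(v)$, the continuity of $E_m$ along bounded decreasing sequences, and the following results.

\begin{theorem}\label{known}\
\begin{enumerate}
\item \cite{Aub78, Yau78, HMW10, DK17, LN15} For $f\in C^\infty(Z)$ and $T>0$, the equation:
\begin{equation}\label{equation}
H_m(\vp)=e^{(\vp-f)/T}\,\nu_Z
\end{equation}
has a unique smooth, strictly $(m,\omega)$-sh solution.
\item \cite{LN15} Every $(m,\omega)$-sh function is a decreasing limit of smooth ones. If $f,g\in C^0(Z)$, then $P_Zf$ is a uniform limit of smooth, strictly $(m,\omega)$-sh functions, $H_m(P_Zf)$ is carried by $\{P_Zf=f\}$, and:
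\[
\frac{d}{dt}\Big|_{t=0}E_m\big(P_Z(f+tg)\big)=\int_Zg\,H_m(P_Zf).
\]
\item \cite{LN15} A Borel set which is null for $H_m(\psi)$, for every $(m,\omega)$-sh function $-1\leq\psi\leq0$, is $m$-polar.
\item \cite{CM21} If $\theta$ is closed and strictly $m$-positive and $f\in C^\infty(Z)$, then the largest $(m,\theta)$-sh function $v\leq f$ is $C^{1,1}$, and:
\[
\theta_v^m\wedge\omega^{p-m}=\mathbf{1}_{\{v=f\}}\,\theta_f^m\wedge\omega^{p-m}.
\]
\end{enumerate}
\end{theorem}

By the implicit function theorem, the solution of \eqref{equation} depends smoothly on $(f,T)$, and varies smoothly in smooth families of manifolds.

We have no control on the geometry of $Y_k$, so our estimates must be independent of $Z$. The first of them is a standard use of the comparison principle.

\begin{lemma}\label{energy_controls}
Let $v\leq w$ and $\psi$ be bounded $(m,\omega)$-sh functions with $|w|,|\psi|\leq M$, and let $0<\e\leq M$. Then:
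\[
\int_{\{w-v>3\e\}}H_m(\psi)\leq\frac{(m+1)(2M)^m}{\e^{m+1}}\big(E_m(w)-E_m(v)\big).
\]
\end{lemma}
\begin{proof}
Set $\delta:=\e/2M$ and $w':=(1-\delta)w+\delta\psi-2\e$. Then $H_m(w')\geq\delta^mH_m(\psi)$, and:
\[
\{w-v>3\e\}\subset\{v<w'\}\subset\{w-v>\e\}.
\]
By the comparison principle, $\delta^m\int_{\{w-v>3\e\}}H_m(\psi)\leq\e^{-1}\int_Z(w-v)H_m(v)$. Now apply \eqref{monotone}.
\end{proof}


\subsection{The Free Energy}


\begin{definition}
Let $\vp$ solve \eqref{equation}. The {\bf free energy} is $F_Z(f,T):=E_m(\vp)$. We also set $F_Z(f,0):=E_m(P_Zf)$.
\end{definition}

The idea of reaching the envelope by letting $T\to0$ is due to Berman \cite{Ber19}.

\begin{lemma}\label{free_energy}
Let $\vp$ solve \eqref{equation}, set $\rho:=e^{(\vp-f)/T}$, and let $A\geq1$ be such that $\omega_f\leq A\omega$.
\begin{enumerate}
\item We have $\min f\leq\vp\leq\max f$ and $\rho\leq A^m$.
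\item For every bounded $(m,\omega)$-sh function $v$:
\[
F_Z(f,T)\geq E_m(v)-T\log\int_Ze^{(v-f)/T}d\nu_Z,
\]
with equality when $v=\vp$.
\item For all $f'\in C^\infty(Z)$ and $T'>0$:
\[
F_Z(f',T')\leq F_Z(f,T)+\int_Z(f'-f)\rho\,d\nu_Z+(T'-T)\int_Z\rho\log\rho\,d\nu_Z.
\]
\item We have $\vp-mT\log A\leq P_Zf$ and $0\leq F_Z(f,T)-F_Z(f,0)\leq mT\log A$. Moreover, $\int_Z|\vp-P_Zf|\,d\nu_Z\to0$ as $T\to0$, at a rate depending only on $m$, $A$ and a bound for $|f|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), evaluate \eqref{equation} at the extrema of $\vp$ and at the maximum of $\vp-f$.

For (2), combine \eqref{concave} with Jensen's inequality:
\[
E_m(v)-E_m(\vp)\leq\int_Z(v-\vp)\rho\,d\nu_Z\leq T\log\int_Ze^{(v-\vp)/T}\rho\,d\nu_Z.
\]

For (3), let $\vp'=f'+T'\log\rho'$ be the solution for $(f',T')$. Apply \eqref{concave} to $\vp'$ and $\vp=f+T\log\rho$, and use that $\int\rho\log\rho'\leq\int\rho\log\rho$ for probability densities.

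For (4), note that $v:=\vp-mT\log A\leq f$ by (1). Hence $v\leq P_Zf$, and $F_Z(f,T)-mT\log A\leq F_Z(f,0)$. Applying (2) to $P_Zf$ gives $F_Z(f,0)\leq F_Z(f,T)$. It follows that $E_m(P_Zf)-E_m(v)\leq mT\log A$. The last claim now follows from Lemma \ref{energy_controls} with $\psi=0$, as $P_Zf-v$ is uniformly bounded for $T\leq1$.
\end{proof}

In particular, $F_Z$ is non-decreasing in $T$ and $1$-Lipschitz in $f$ for the uniform norm.


\subsection{Random Subvarieties}


We give $H^0(X,L^k)$ the inner product of $L^2(\nu_X)$, and $V_k:=H^0(X,L^k)^{\oplus r}$ the corresponding norm and standard Gaussian measure. For $s\in V_k$ and $0\leq i\leq r$, set:
\[
Y_s^i:=\{s_1=\dots=s_i=0\},\qquad Y_s:=Y_s^r.
\]
Let $V_k^\circ$ be the set of $s$ for which each $Y_s^i$ is cut out transversally. We always take $k$ large. By Bertini's theorem, $V_k^\circ$ is then a non-empty Zariski open set, over which each $Y_s^i$ is connected, with volume $d_i:=\int_{Y_s^i}\omega^{n-i}=k^i\int_X\omega^n$.

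Let $B_k$ be the Bergman function of $H^0(X,L^k)$, and define:
\[
b_k:=\frac1{2k}\log B_k,\qquad\omega_k:=\omega+dd^cb_k.
\]
Then $k\omega_k$ is the pull-back of the Fubini-Study form under the Kodaira embedding. In this embedding $Y_k$ is a uniformly distributed linear section of $X$, and $\EE[Y_k]=k^r\omega_k^r$ as currents. By \cite{Tia90, Zel98}, $B_k$ is comparable to $k^n$ and $b_k\to0$ in $C^\infty$.


\section{A Slicing Inequality}\label{section_slicing}


In this section, we prove Theorem \ref{slicing_intro} and deduce a lower bound for the expected free energy of $Y_k$.


\subsection{Envelopes of $(m-1)$-subharmonic functions}


Restriction to a hypersurface loses only one degree of positivity. The next result says that this degree can be recovered without lowering the energy, even though the function itself is lowered. The proof interpolates through the operators $H_m+\tau H_{m-1}$, whose ellipticity goes back to Krylov \cite{Kry95}.

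\begin{proposition}\label{envelope_raises}
If $u$ is smooth and strictly $(m-1,\omega)$-sh on $Z$, then:
\[
E_m(u)\leq E_m(P_Zu).
\]
\end{proposition}
\begin{proof}
Let $(\Sigma,\eta)$ be a flat elliptic curve, and give $Z\times\Sigma$ the metric $\omega+\eta$. For $\tau\geq0$, the form:
\[
\theta^\tau:=\omega+\frac{p+1-m}{m}\,\tau\eta
\]
is strictly $m$-positive, since $p\geq m$. If $v$ is a function on $Z$, then $(\theta^\tau_v)^m\wedge(\omega+\eta)^{p+1-m}$ is a fixed positive multiple of $(H_m(v)+\tau H_{m-1}(v))\wedge\eta$. The corresponding energy is $E_m+\tau E_{m-1}$.

Let $u_\tau$ be the largest $(m,\theta^\tau)$-sh function on $Z\times\Sigma$ below $u$. It is invariant under the translations of $\Sigma$, so it is a function on $Z$, and as such it is $(m-1,\omega)$-sh. By Theorem \ref{known}(4), it is $C^{1,1}$ and:
\begin{equation}\label{shifted_maximal}
H_m(u_\tau)+\tau H_{m-1}(u_\tau)=0\quad\text{ on }\{u_\tau<u\}.
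\end{equation}
The elementary symmetric functions satisfy $\sigma_j(\lambda,t)=\sigma_j(\lambda)+t\sigma_{j-1}(\lambda)$. This shows that $u_0=P_Zu$, and that $u_{\tau_0}=u$ for some large $\tau_0$.

Let $s<t$. Then $u_s$ is $(m,\theta^t)$-sh, so $u_s\leq u_t\leq u$, and $u_t-u_s$ vanishes where $u_s=u$. Using \eqref{concave} on $Z\times\Sigma$, then \eqref{shifted_maximal}, and then \eqref{monotone}, we find:
\begin{align*}
(E_m+tE_{m-1})(u_t)&-(E_m+tE_{m-1})(u_s)\\
&\leq\int_Z(u_t-u_s)\big(H_m(u_s)+tH_{m-1}(u_s)\big)\\
&=(t-s)\int_Z(u_t-u_s)H_{m-1}(u_s)\\
&\leq m(t-s)\big(E_{m-1}(u_t)-E_{m-1}(u_s)\big).
\end{align*}
Since $E_{m-1}(u_t)\geq E_{m-1}(u_s)$, the left-hand side is at least $E_m(u_t)-E_m(u_s)$. Summing over the partition of $[0,\tau_0]$ into $N$ equal intervals gives:
\[
E_m(u)-E_m(P_Zu)\leq\frac{m\tau_0}{N}\big(E_{m-1}(u)-E_{m-1}(P_Zu)\big).
\]
We conclude by letting $N\to\infty$.
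\end{proof}


\subsection{Linear sections}


\begin{proof}[Proof of Theorem \ref{slicing_intro}]
A uniformly distributed linear subspace is an intersection of independent, uniformly distributed hyperplanes. By induction, it is enough to prove the inequality when $p=n-1$. By decreasing approximation, we may also assume that $f$ is continuous.

Let $u\leq f$ be smooth and strictly $(m,\omega)$-sh. Its restriction to a smooth hyperplane section $Y$ is strictly $(m-1,\omega)$-sh, so Proposition \ref{envelope_raises} gives:
\[
E_m(P_Yf)\geq E_m(P_Yu)\geq E_m(u|_Y).
\]
Crofton's formula $\EE[Y]=\omega$ shows that $\EE[E_m(u|_Y)]=E_m(u)$. By Theorem \ref{known}(2), we can let $u$ tend uniformly to $P_Xf$, which proves the inequality.

Now let $\vp\in\mSH(X,\omega)$, $\vp\leq0$, and set $v_j:=\max\{\vp/j,-1\}$. By \eqref{concave} and the Chern-Levine-Nirenberg inequality:
\[
-E_m(v_j)\leq\int_X(-v_j)H_m(v_j)\leq\frac1j\int_X(-\vp)H_m(v_j)\leq\frac Cj.
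\]
Hence the non-negative random variables $-E_m(P_Yv_j)$ have expectation at most $C/j$, and their lower limit is almost surely zero. We have $P_Yv_j=-1$ on $\{\vp=-\infty\}\cap Y$. Lemma \ref{energy_controls}, with $w=0$, $M=1$ and $\e=1/4$, shows that this set is then null for every $H_m(\psi)$ with $-1\leq\psi\leq0$. It is $m$-polar by Theorem \ref{known}(3).
\end{proof}

\begin{corollary}\label{lower_bound}
For $f\in C^\infty(X)$ and $T>0$, we have:
\[
\liminf_{k\to\infty}\EE\big[F_{Y_k}(f,T)\big]\geq F_X(f,T).
\]
\end{corollary}
\begin{proof}
Let $u$ solve \eqref{equation} on $X$. For large $k$, $u$ is also $(m,\omega_k)$-sh with respect to the metric $\omega_k$. We apply Theorem \ref{slicing_intro} to $ku$ in the Kodaira embedding and divide by $k$. Using a superscript for objects defined by $\omega_k$, we get:
\[
\EE\big[E_m^{\omega_k}(P_{Y_k}^{\omega_k}u)\big]\geq E_m^{\omega_k}(u)=E_m(u)+o(1).
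\]
If $v$ is bounded and $\omega_k$-psh on $Y_k$, then $v+b_k$ is $\omega$-psh, and $E_m(v+b_k)=E_m^{\omega_k}(v)+E_m(b_k)$ on $Y_k$. As $b_k\to0$ uniformly, it follows that $\EE[E_m(P_{Y_k}u)]\geq E_m(u)+o(1)$.

Now apply Lemma \ref{free_energy}(2) to $P_{Y_k}u\leq u$, and use Jensen's inequality:
\[
\EE\big[F_{Y_k}(f,T)\big]\geq E_m(u)+o(1)-T\log\EE\int_{Y_k}e^{(u-f)/T}d\nu_{Y_k}.
\]
The last expectation tends to $\int_Xe^{(u-f)/T}d\nu_X=1$.
\end{proof}


\section{Concentration of the Free Energy}\label{section_concentration}


In this section and the next, we fix $f\in C^\infty(X)$, $T>0$, and $A\geq1$ with $\omega_f\leq A\omega$. We regard $F(s):=F_{Y_s}(f,T)$ as a function on $V_k^\circ$. It is smooth, invariant under scaling, and bounded by $\sup|f|$.


\subsection{Variation in families}


Let $\pi:\mathcal{Y}^i\to V_k^\circ$ be the family with fibers $Y_s^i$. We keep writing $\omega$ for its pull-back to $\mathcal{Y}^i\subset V_k^\circ\times X$. Define:
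\[
\hh(s):=\frac1k\sum_{i=1}^r\int_{Y_s^{i-1}}\log|s_i|\,d\nu_{Y_s^{i-1}}.
\]
This is a normalized archimedean height of $Y_s$, and the next lemma is the familiar formula for the curvature of the Deligne pairing (cf. \cite{Zha96}).

\begin{lemma}\label{height}
On $V_k^\circ$, we have $dd^c\hh=d_r^{-1}\pi_*(\omega^{m+1}|_{\mathcal{Y}^r})\geq0$. Moreover:
\[
\hh(\lambda s)=\hh(s)+\frac rk\log|\lambda|,\qquad\hh(s)\leq\frac rk\log\big(Ck^{n/2}\|s\|\big).
\]
\end{lemma}
\begin{proof}
Set $\gamma_i:=d_i^{-1}\pi_*(\omega^{n-i+1}|_{\mathcal{Y}^i})$, so that $\gamma_0=0$. The $i$-th term of $\hh$ is the continuous function $d_i^{-1}\pi_*(\log|s_i|\,\omega^{n-i+1}|_{\mathcal{Y}^{i-1}})$. By the Poincar\'e-Lelong formula on $\mathcal{Y}^{i-1}$, its $dd^c$ is $\gamma_i-\gamma_{i-1}$. Summing gives the first claim. The homogeneity is clear, and the upper bound follows from $|s_i|^2\leq B_k\|s\|^2$.
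\end{proof}

Fiberwise solutions of Monge-Amp\`ere equations are usually studied through lower bounds on their variation, as in \cite{Sch12}. We need an upper bound, and it is essential that it does not involve the curvature of the fibers.

\begin{proposition}\label{psh}
The function $G:=A^{m+1}\hh-F$ is plurisubharmonic on $V_k^\circ$.
\end{proposition}
\begin{proof}
We restrict the family $\mathcal{Y}^r$ to a holomorphic disc in $V_k^\circ$, so that the total space has dimension $m+1$. The solutions of \eqref{equation} on the fibers form a smooth function $\Phi$ on the total space. Set $\rho:=e^{(\Phi-f)/T}$. Since $dd^c$ commutes with $\pi_*$, the definition of $E_m$ gives:
\begin{equation}\label{ddc_F}
dd^cF=\frac1{(m+1)d_r}\,\pi_*\big(\omega_\Phi^{m+1}-\omega^{m+1}\big).
\end{equation}

We first claim that, pointwise:
\begin{equation}\label{pointwise}
\omega_\Phi^{m+1}\leq(m+1)\,\rho\,\omega_\Phi\wedge\omega^m.
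\end{equation}
Choose an $\omega$-orthonormal basis of the tangent space of the fiber, and complete it by a transverse vector which is $\omega$-orthogonal to the fiber. In this basis:
\[
\omega=\begin{pmatrix}I&0\\0&c\end{pmatrix},\qquad\omega_\Phi=\begin{pmatrix}B&b\\b^*&a\end{pmatrix},
\]
where $c\geq0$, $B>0$ and $\det B=\rho$. After removing a common positive factor, the left-hand side of \eqref{pointwise} is $\rho(a-b^*B^{-1}b)$ and the right-hand side is $\rho(a+c\,\mathrm{tr}B)$. This proves the claim.

Next, $\pi_*(\rho\,\omega^m)=d_r$ is constant, so $\pi_*(dd^c\rho\wedge\omega^m)=0$. Convexity of the exponential gives $T\,dd^c\rho\geq\rho(\omega_\Phi-\omega_f)$. Using that $\omega\geq0$, and that $\rho\leq A^m$ by Lemma \ref{free_energy}(1), we obtain:
\[
\pi_*(\rho\,\omega_\Phi\wedge\omega^m)\leq\pi_*(\rho\,\omega_f\wedge\omega^m)\leq A^{m+1}\pi_*\omega^{m+1}.
\]
Together with \eqref{ddc_F}, \eqref{pointwise} and Lemma \ref{height}, this shows $dd^cF\leq A^{m+1}dd^c\hh$.
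\end{proof}


\subsection{Gaussian estimates}


The following is a Gaussian form of well-known inequalities for quasi-psh functions on projective space, see \cite{Ale81, DS06}.

\begin{lemma}\label{Gaussian}
Let $\psi$ be psh on $\C^N$, with $\psi(\lambda s)=\psi(s)+\log|\lambda|$ and $\max_{\|s\|=1}\psi=0$. If $s$ is a standard Gaussian vector, then $\EE\,e^{|\psi(s)|}\leq C\sqrt N$ for an absolute constant $C$.
\end{lemma}
\begin{proof}
First, $\EE\,e^{\psi}\leq\EE\|s\|\leq\sqrt N$. Next, let $e$ be a unit vector with $\psi(e)=0$. Fix $s'\perp e$, and consider the subharmonic function $g(\zeta):=\psi(\zeta e+s')$. Its mean over $\{|\zeta-\zeta_0|=R\}$ equals $\log R$ plus the mean of $\psi(e+t(\zeta_0e+s'))$ over $\{|t|=1/R\}$. The latter tends to $\psi(e)=0$ as $R\to\infty$. By Jensen's formula, the Riesz measure $\sigma$ of $g$ has mass $1$, and:
\[
g(\zeta_0)=\int\log|\zeta_0-a|\,d\sigma(a).
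\]
Hence $e^{-g(\zeta)}\leq\int|\zeta-a|^{-1}d\sigma(a)$. The Gaussian mean of $|\zeta-a|^{-1}$ is bounded uniformly in $a$, so integrating over $s'$ gives $\EE\,e^{-\psi}\leq C$.
\end{proof}

\begin{proposition}\label{concentration}
There are real numbers $c_k$, and a constant $C$ independent of $k$, such that for all $t>0$:
\begin{equation}\label{tail}
\PP\Big(|F_{Y_k}(f,T)-c_k|>C\,\frac{t+\log k}{k}\Big)\leq e^{-t}.
\end{equation}
Moreover, for every $s\in V_k^\circ$:
\begin{equation}\label{one_is_enough}
c_k\leq F(s)-A^{m+1}\,\hh\big(s/\|s\|\big)+C\,\frac{\log k}{k}.
\end{equation}
\end{proposition}
\begin{proof}
The psh functions $\hh$ and $G$ are locally bounded above near each point of $V_k$, so they extend to psh functions on $V_k$. Let $\hh^*$ and $G^*$ be their maxima on the unit sphere, and set $c_k:=A^{m+1}\hh^*-G^*$. Lemma \ref{Gaussian} applies to:
\[
\frac kr(\hh-\hh^*)\quad\text{ and }\quad\frac{k}{rA^{m+1}}(G-G^*),
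\]
with $N=\dim V_k=O(k^n)$. Since $F-c_k=A^{m+1}(\hh-\hh^*)-(G-G^*)$, Markov's inequality gives \eqref{tail}. For \eqref{one_is_enough}, use that $G^*\geq G(s/\|s\|)$, and that $\hh^*\leq C\log k/k$ by Lemma \ref{height}.
\end{proof}


\section{Construction of a Special Subvariety}\label{section_construction}


We now construct one $s\in V_k^\circ$ for which the right-hand side of \eqref{one_is_enough} is at most $F_X(f,T)$ plus a small error.


\subsection{The periodic model}


By Mattuck's theorem (\cite{Mat58}, see also \cite[\S17.4]{BL04}), there is an $n$-dimensional principally polarized abelian variety $\TT=\C^n/\Lambda$ on which every Hodge class is a multiple of a power of the polarization. Fix a very ample line bundle on $\TT$, and choose linear coordinates in which its translation invariant curvature form is $\omega_0:=dd^c|z|^2$. Its sections are entire functions $\vartheta$ such that:
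\begin{equation}\label{automorphy}
\vartheta(z+\lambda)=a_\lambda\,e^{2z\cdot\overline\lambda+|\lambda|^2}\,\vartheta(z),\qquad\lambda\in\Lambda,
\end{equation}
for fixed constants $|a_\lambda|=1$. In particular, $|\vartheta|e^{-|z|^2}$ is periodic. Choose sections $\vartheta_1,\ldots,\vartheta_r$ which transversally cut out a connected $m$-dimensional submanifold $W\subset\TT$. Let $\widetilde W\subset\C^n$ be its preimage.

Write $\Gamma$ for the cone of constant $(1,1)$-forms which are strictly $m$-positive with respect to $\omega_0$, and set $\kappa(\alpha):=\alpha^m\wedge\omega_0^{n-m}/\omega_0^n$.

\begin{lemma}\label{corrector}
There are functions $\chi_\alpha\in C^\infty(\TT)$, depending continuously on $\alpha\in\Gamma$, such that on $W$:
\[
\alpha+dd^c\chi_\alpha>0,\qquad(\alpha+dd^c\chi_\alpha)^m=\kappa(\alpha)\,\omega_0^m.
\]
\end{lemma}
\begin{proof}
Let $S\subset W$ be an irreducible subvariety of dimension $1\leq j\leq m$. Its class in $\TT$ is $c\,[\omega_0]^{n-j}$ for some $c>0$. Hence, for every $\alpha\in\Gamma$:
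\[
\int_S\alpha^j=c\int_\TT\alpha^j\wedge\omega_0^{n-j}>0.
\]
By Demailly-P\u aun \cite{DP04}, the K\"ahler cone of $W$ is a connected component of the set of real $(1,1)$-classes with this positivity property. Since $\Gamma$ is convex and contains $\omega_0$, each class $[\alpha|_W]$ is K\"ahler.

Taking $S=W$ also shows that $\int_W\alpha^m=\kappa(\alpha)\int_W\omega_0^m$. Yau's theorem \cite{Yau78} now gives a unique solution with mean zero on $W$, which depends smoothly on $\alpha$. We extend it to $\TT$ by a fixed continuous linear extension operator.
\end{proof}


\subsection{Transplanting the model}


We reproduce $\widetilde W$ at scale $k^{-1/2}$ on most of $X$, by cutting off local sections in the manner of \cite{Tia90, Don96}. The functions $\chi_\alpha$ play the role of the correctors in periodic homogenization \cite{Eva89}.

\begin{proposition}\label{special}
Let $u$ be smooth and strictly $(m,\omega)$-sh on $X$, and write $H_m(u)=\rho\,\nu_X$. There is a constant $C$ such that, for every $\e>0$ and all $k\geq k_0(\e)$, there exist $s\in V_k^\circ$ and $\phi\in C^\infty(X)$ with the following properties:
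\begin{enumerate}
\item $\|s\|\leq C$, and $\int_{Y_s^{i-1}}\big|\log|s_i|\big|\,d\nu_{Y_s^{i-1}}\leq C\log k$ for $1\leq i\leq r$.
\item $|\phi-u|\leq C/k$ and $-C\omega\leq dd^c\phi\leq C\omega$ on $X$.
\item Outside a subset of $Y_s$ of $\nu_{Y_s}$-measure at most $\e$, the restriction of $\omega_\phi$ to $Y_s$ is positive and satisfies $|\omega_\phi^m/\omega^m-\rho|\leq\e$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a large number $R$, to be chosen depending on $\e$. Below, $C$ is independent of $R$ and $k$, and $o(1)$ tends to zero as $k\to\infty$ with $R$ fixed.

Near each point of $X$, choose normal coordinates and a normal frame of $L$, and rescale the coordinates by $\sqrt k$. This gives coordinates $z$ and a holomorphic frame $e$ of $L^k$ such that, on the cube $(-R,R)^{2n}$:
\[
|e|=e^{-|z|^2+o(1)},\qquad k\omega=\omega_0+o(1),\qquad k\omega_u=\alpha+o(1).
\]
Here $\alpha$ is a constant form in a fixed compact subset of $\Gamma$, and $\rho=\kappa(\alpha)+o(1)$ on the cube. For large $k$, we can find disjoint cubes $Q_j$ of this kind which cover $X$ up to a set of measure $1/R$. Indeed, it suffices to tile small coordinate patches, on which $\omega$ is nearly constant, by slightly separated cubes. Let $e_j$ and $\alpha_j$ be the frame and the form attached to $Q_j$.

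Let $0\leq\zeta\leq1$ be a cut-off function on $(-R,R)^{2n}$ which equals $1$ at distance more than $\sqrt R$ from the boundary, with first and second derivatives bounded by $CR^{-1/2}$. We define sections $\sigma_i$ of $L^k$ and a function $\phi$ by:
\[
\sigma_i:=\zeta\,\vartheta_i\,e_j,\qquad\phi:=u+\frac1k\,\zeta\,\chi_{\alpha_j}\qquad\text{ on }Q_j,
\]
and by $\sigma_i:=0$ and $\phi:=u$ elsewhere. Property (2) is then clear. Where $\zeta=1$, we have:
\begin{equation}\label{corrected}
k\omega_\phi=\alpha_j+dd^c\chi_{\alpha_j}+o(1).
\end{equation}

We have $|\sigma_i|\leq C$, and $|\overline\partial\sigma_i|\leq CR^{-1/2}$ in the metric $k\omega$. By H\"ormander's estimate, there are holomorphic sections $s_i'$ with $\|s_i'-\sigma_i\|\leq CR^{-1/2}$.

To obtain (1), we perturb these sections one at a time. Suppose that $s_1,\ldots,s_{i-1}$ have been chosen, and let $b$ be uniformly distributed in the ball of radius $1/k$ in $H^0(X,L^k)$. The law of $b$ is invariant under multiplication by $e^{\sqrt{-1}t}$, so for each $x\in X$:
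\begin{align*}
\EE\log|s_i'(x)+b(x)|\geq\EE\log|b(x)|&\geq\log\frac{B_k(x)^{1/2}}{k}-C\log\dim V_k\\
&\geq-C\log k.
\end{align*}
We also have $\log|s_i'+b|\leq C\log k$ everywhere. Integrating over $Y_s^{i-1}$, we see that $s_i:=s_i'+b$ satisfies the bound in (1) with probability at least $1/2$. It is almost surely transverse on $Y_s^{i-1}$. This produces $s\in V_k^\circ$ satisfying (1), with $\|s-\sigma\|\leq CR^{-1/2}$.

It remains to check (3). Let $D$ be a fundamental parallelotope of $\Lambda$, translated so that $\widetilde W\cap\partial D$ has measure zero in $\widetilde W$. Let $D'$ be an open ball containing $\overline D$. We call a cell $D+\lambda\subset Q_j$ \emph{good} if $\zeta=1$ on $D'+\lambda$ and:
\[
\int_{D'+\lambda}|s-\sigma|^2\,(k\omega)^n\leq R^{-1/2}.
\]
The balls $D'+\lambda$ have bounded overlap, and $\int_X|s-\sigma|^2(k\omega)^n\leq Ck^n/R$. So the second condition fails for at most $Ck^nR^{-1/2}$ cells. Thus the good cells cover $X$ up to a set of measure $CR^{-1/2}$.

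Consider a good cell. Write $s$ in the frame $e_j$, translate by $\lambda$, and divide by the factor in \eqref{automorphy}. The result is a holomorphic map $D'\to\C^r$ which is within $CR^{-1/4}$ of $(\vartheta_1,\ldots,\vartheta_r)$ in $L^2(D')$, and hence in $C^2$ near $\overline D$. Since $W$ is cut out transversally, $Y_s$ is therefore as close as we like to $\widetilde W$ in $C^1$ near the cell, once $R$ and then $k$ are large.

By \eqref{corrected} and Lemma \ref{corrector}, the inequalities in (3) now hold at every point of $Y_s$ in a good cell. Moreover, the integral of $(k\omega)^m$ over the part of $Y_s$ in such a cell is as close as we like to:
\[
\int_W\omega_0^m=\int_D\omega_0^n,
\]
which is the $(k\omega)^n$-volume of the cell, up to $o(1)$. Since $\int_{Y_s}(k\omega)^m=\int_X(k\omega)^n$, the good cells carry all but $\e$ of the measure $\nu_{Y_s}$.
\end{proof}


\subsection{The free energy of the special subvariety}


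\begin{proposition}\label{upper_bound}
The numbers $c_k$ of Proposition \ref{concentration} satisfy:
\[
\limsup_{k\to\infty}c_k\leq F_X(f,T).
\]
\end{proposition}
\begin{proof}
Let $u$ solve \eqref{equation} on $X$, so that $\rho=e^{(u-f)/T}$. Fix $\e>0$, take $s$ and $\phi$ from Proposition \ref{special}, and set $Y:=Y_s$. By property (1), $\hh(s/\|s\|)\geq-C\log k/k$. In view of \eqref{one_is_enough}, it suffices to show that:
\begin{equation}\label{goal}
F(s)\leq E_m(u)+C\e+o(1).
\end{equation}

Property (1) also shows that the currents:
\[
k^{-i}[Y_s^i]-k^{1-i}\,\omega\wedge[Y_s^{i-1}]=k^{-i}\,dd^c\big(\log|s_i|\,[Y_s^{i-1}]\big)
\]
tend to zero. Hence $k^{-r}[Y]\to\omega^r$. Together with property (2), this gives:
\begin{equation}\label{equidistributed}
E_m(\phi|_Y)=E_m(u)+o(1),\qquad\int_Y\rho\,d\nu_Y=1+o(1).
\end{equation}

From now on we work on $Y$. For $0\leq t\leq1$, the signed measure $H_m(t\phi)$ has mass $1$ and uniformly bounded density. It is positive outside a set of measure $\e$, because $\omega_{t\phi}=(1-t)\omega+t\omega_\phi$. By Theorem \ref{known}(4), the probability measure $H_m(P_Y(t\phi))$ is dominated by its positive part. Thus, in total variation:
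\[
\big\|H_m(P_Y(t\phi))-H_m(t\phi)\big\|\leq C\e.
\]
Set $\psi:=P_Y\phi$. By Theorem \ref{known}(2):
\[
E_m(\psi)-E_m(\phi)=\int_0^1\int_Y\phi\,\big(H_m(P_Y(t\phi))-H_m(t\phi)\big)\,dt\leq C\e.
\]
By property (3), we also have $\|H_m(\psi)-\rho\,\nu_Y\|\leq C\e$.

Finally, let $\vp$ solve \eqref{equation} on $Y$, and recall that $|\vp|\leq\sup|f|$. Since $H_m(\psi)$ is carried by $\{\psi=\phi\}$, \eqref{concave} gives:
\begin{align*}
F(s)=E_m(\vp)&\leq E_m(\psi)+\int_Y(\vp-\phi)H_m(\psi)\\
&\leq E_m(\phi)+\int_Y(\vp-u)\rho\,d\nu_Y+C\e+o(1).
\end{align*}
The inequality $x\leq e^x-1$ shows that $(\vp-u)\rho\leq T(e^{(\vp-f)/T}-\rho)$. The last integral is therefore at most $T(1-\int_Y\rho\,d\nu_Y)$, and \eqref{goal} follows from \eqref{equidistributed}.
\end{proof}


\section{The Convergence Theorems}\label{section_convergence}


We begin by combining the two bounds on the free energy.

\begin{theorem}\label{energy_limit}
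Almost surely, $F_{Y_k}(f,T)\to F_X(f,T)$ for all $f\in C^\infty(X)$ and $T>0$, and $F_{Y_k}(f,0)\to F_X(f,0)$ for all $f\in C^0(X)$.
\end{theorem}
\begin{proof}
Fix a smooth $f$ and $T>0$. By \eqref{tail}, $\EE[F_{Y_k}(f,T)]-c_k\to0$. Corollary \ref{lower_bound} and Proposition \ref{upper_bound} then show that $c_k\to F_X(f,T)$. Taking $t=2\log k$ in \eqref{tail}, the Borel-Cantelli lemma gives almost sure convergence.

We apply this to a countable dense set of pairs $(f,T)$. The convergence extends to all pairs, since $F_Z$ is $1$-Lipschitz in $f$ and monotone in $T$, and $F_X$ is continuous. The case $T=0$ follows from Lemma \ref{free_energy}(4) when $f$ is smooth, and by uniform approximation when $f$ is continuous.
\end{proof}

We now work on the event of Theorem \ref{energy_limit}, and use the following elementary fact. Suppose that $g_k\to g$ pointwise near $0\in\mathbb{R}$, that $g_k(t)\leq g_k(0)+a_kt$, and that $g$ is differentiable at $0$. Then $a_k\to g'(0)$.

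\begin{proof}[Proof of Theorem \ref{equation_intro}]
Set $\rho_k:=e^{(\vp_k-f)/T}$ and $\rho:=e^{(\vp-f)/T}$. The function $F_X$ is differentiable, so its derivatives are the linear terms in Lemma \ref{free_energy}(3). We apply the fact above, first varying $f$ and then varying $T$. This gives:
\[
\rho_k\,\nu_{Y_k}\to\rho\,\nu_X\ \text{ weakly},\qquad\int_{Y_k}\rho_k\log\rho_k\,d\nu_{Y_k}\to\int_X\rho\log\rho\,d\nu_X.
\]
The case $f=0$ of the first statement says that $\nu_{Y_k}\to\nu_X$. Since $\rho$ is smooth and positive, it follows that:
\[
\int_{Y_k}\Big(\rho_k\log\frac{\rho_k}{\rho}-\rho_k+\rho\Big)d\nu_{Y_k}\to0.
\]
The $\vp_k$ are uniformly bounded by Lemma \ref{free_energy}(1), so the integrand is at least $c\,|\vp_k-\vp|^2$, with $c>0$ independent of $k$. This proves the theorem for $q=2$, and then for all $q$ by boundedness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{envelope_intro}]
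The convergence of the energies is part of Theorem \ref{energy_limit}. For $g\in C^0(X)$, \eqref{concave} and Theorem \ref{known}(2) give:
\[
F_{Y_k}(f+tg,0)\leq F_{Y_k}(f,0)+t\int_{Y_k}g\,H_m(P_{Y_k}f).
\]
They also show that $F_X(f+tg,0)$ has derivative $\int_Xg\,H_m(P_Xf)$ at $t=0$. Hence the measures converge.

For smooth $f$, the convergence of the envelopes follows from Theorem \ref{equation_intro} and Lemma \ref{free_energy}(4), on letting $k\to\infty$ and then $T\to0$. It extends to continuous $f$, as $P_Z$ is $1$-Lipschitz for the uniform norm.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Fekete_intro}]
Fix $k$ and let $N\to\infty$. By \cite{Ber09, BB10}, $\frac1{2N}\log\sum|S_i|^2$ converges uniformly on $Y_k$ to $P_{Y_k}f$. By \cite{BBW11}, $\mu_{k,N}$ converges weakly to $H_m(P_{Y_k}f)$. Now apply Theorem \ref{envelope_intro}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sections_intro}]
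Since $\EE[Y_k]=k^r\omega_k^r$, for large $k$ and every measurable $g\geq0$ we have:
\begin{equation}\label{L1}
\EE\int_{Y_k}g\,d\nu_{Y_k}\leq2\int_Xg\,d\nu_X.
\end{equation}

Suppose first that $\vp\in\mSH(X,\omega)$. By \eqref{L1} and Theorem \ref{known}(2), we may assume that $\vp$ is smooth. Theorem \ref{envelope_intro} then shows that $P_{Y_k}\vp-\vp\to0$ in $L^1(\nu_{Y_k})$. On $Y_k$, every $\omega$-psh function is an $L^1$ limit of functions $\frac1N\log|S|$ with $S\in H^0(Y_k,L^N)$ \cite{Dem92, Gue99}. A large power of such an $S$ extends to $X$, so this direction is proved.

Conversely, suppose that the infimum tends to zero in probability. Choose smooth functions $g_j$ such that $g:=\sum2^j|\vp-g_j|$ is integrable. By \eqref{L1} and Fatou's lemma, we can fix an outcome and a subsequence of the $k$ along which:
\begin{itemize}
\item the conclusion of Theorem \ref{equation_intro} holds, and $k^{-r}[Y_k]\to\omega^r$ \cite{SZ08};
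\item $\int g\,d\nu_{Y_k}$ is bounded;
\item there are $\omega$-psh functions $\psi_k$ on $Y_k$ with $\int|\psi_k-\vp|\,d\nu_{Y_k}\to0$.
\end{itemize}
Then $\limsup_k\int|\psi_k-g_j|\,d\nu_{Y_k}\leq C2^{-j}$. We may therefore pass to the limit in any integral over $Y_k$ whose integrand is continuous on $X$ and Lipschitz in $\psi_k$. For smooth $\chi\geq0$, we have $\int_{Y_k}(\chi\omega+\psi_k\,dd^c\chi)\wedge\omega^{m-1}\geq0$, and in the limit $\omega_\vp\wedge\omega^{n-1}\geq0$. After changing $\vp$ on a null set, it is thus $(1,\omega)$-sh, and in particular upper semicontinuous.

Let $f\geq\vp$ be smooth, with $\omega_f\leq A\omega$. We claim that $\vp\leq P_Xf$. Let $v_k$ and $v$ solve \eqref{equation} on $Y_k$ and on $X$. Given $0<\e<1$, set $\delta:=\e/(3+3\sup|f|)$ and:
\[
U_k:=\{v_k<(1-\delta)\psi_k-\e\}.
\]
This set is unchanged if we truncate $\psi_k$ from below at a very negative level, so the comparison principle applies to it. At points of $U_k$ where $\psi_k\leq f+\e/3$, we have $v_k\leq f-\e/3$. Hence:
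\[
\delta^m\nu_{Y_k}(U_k)\leq\int_{U_k}H_m(v_k)\leq e^{-\e/(3T)}+A^m\,\nu_{Y_k}\big(\{\psi_k>f+\e/3\}\big).
\]
The last term tends to zero, since $\vp\leq f$. Using Theorem \ref{equation_intro}, we obtain:
\[
\nu_X\big(\{v<(1-\delta)\vp-\e\}\big)\leq\delta^{-m}e^{-\e/(3T)}.
\]
By Lemma \ref{free_energy}(4), $v\leq P_Xf+mT\log A$. Letting $T\to0$ and then $\e\to0$ shows that $\vp\leq P_Xf$ almost everywhere. The inequality then holds everywhere, as both functions are $(1,\omega)$-sh.

Finally, let smooth functions $f_j$ decrease to $\vp$. Then $\vp\leq P_Xf_j\leq f_j$, so $\vp$ is the decreasing limit of the $(m,\omega)$-sh functions $P_Xf_j$. Therefore $\vp\in\mSH(X,\omega)$.
\end{proof}


\end{document}
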